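\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\fine}{\mathrm{fine}}
\newcommand{\coarse}{\mathrm{coarse}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{On optimal expanders and iterated products of sum sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite set $A\subset\C$ satisfies
$$|A\cdot(A\pm A)|\geq |A|^{2-o(1)},$$
and that, for each fixed $k$, the $k$-fold product set of $A\pm A$ has at least $|A|^{k-o(1)}$ elements. Both exponents are best possible. The case $k=3$ settles a conjecture of Balog and Roche-Newton.

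These estimates are instances of one theorem: among any $|A|$ translates of $A$ there is one which, under multiplication, enlarges \emph{every} set of polynomial size by a factor $|A|^{1-o(1)}$. The proof is an induction on scales over all the places of a number field, based on the product formula.

It also follows that a sum set or difference set $D=A\pm A$ satisfies the sharp bound $|D\cdot D|\geq|D|^{3/2-o(1)}$, and that $k\times k$ matrices with entries in $A$ have at least $|A|^{k-o(1)}$ distinct determinants.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines, up to a subpolynomial factor, how much a finite set must grow when it is multiplied by a sum set. The starting point is the estimate
\begin{equation}\label{rr}
|(A\pm A)\cdot(A\pm A)|\gg\frac{|A|^2}{\log|A|},\qquad A\subset\R,
\end{equation}
which Roche-Newton and Rudnev, \cite{RR}, obtained by adapting the Guth--Katz theorem on distinct distances, \cite{GK}, to the Minkowski plane. Here $A+B$, $A-B$, $A\cdot B$ and $A:B$ denote the sets of pairwise sums, differences, products and ratios, with division by zero omitted. We write $A^{(k)}$ for the $k$-fold product set and $A^*=A\setminus\{0\}$. The symbols $\ll,\gg,O$ hide absolute constants, unless a subscript says otherwise.

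We show that one of the two sum sets in \eqref{rr} can be replaced by $A$ itself, and that every further factor contributes a full power of $|A|$. Namely, for finite $A\subset\C$ and fixed $k$,
\begin{equation}\label{new}
|A\cdot(A\pm A)|\geq|A|^{2-o(1)},\qquad\quad |(A\pm A)^{(k)}|\geq|A|^{k-o(1)}.
\end{equation}
The set $A=\{1,\dots,n\}$ shows that neither exponent can be increased. By the multiplication table theorem, see \cite{F}, some loss is unavoidable.

In \cite{RR} a function is called an \emph{expander} if it takes at least $|A|^{2-o(1)}$ values when its variables range over $A$. Expanders are viewed there as approximations to the Erd\H os--Szemer\'edi conjecture, \cite{ES}, which get harder as the number of variables drops. Several expected statements of this kind have recently turned out to be false. Bloom, Sawin, Schildkraut and Zhelezov, \cite{BSSZ}, disproved the Erd\H os--Szemer\'edi conjecture over $\R$. Roche-Newton, Schildkraut and Warren, \cite{RSW}, showed that $x(y+1)$ and $xy+z$ are not expanders, and Pohoata, \cite{P}, refuted the conjecture of Elekes on polynomials in two variables. By \eqref{new}, the polynomial $x(y+z)$ is an expander nonetheless.

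The previously known bounds were far from \eqref{new}. For $A\cdot(A\pm A)$, the Szemer\'edi--Trotter theorem gives the exponent $3/2$. Murphy, Roche-Newton and Shkredov, \cite{MRS1,MRS2}, went beyond it, but the later refinements, such as the exponent $3/2+1/34$ for $A\cdot(A-A)$ in \cite{R}, have stayed close to this threshold. For three factors, Balog and Roche-Newton, \cite{BR}, conjectured that $|(A-A)^{(3)}|\gg_\varepsilon|A|^{3-\varepsilon}$. Balog, Roche-Newton and Zhelezov, \cite{BRZ}, proved the exponent $2+1/8$, with an improvement to $2+5/38$, and conjectured that the exponent for $(A-A)^{(k)}$ tends to infinity with $k$. Unbounded growth can be extracted from the weak polynomial Freiman--Ruzsa theorem, \cite{GGMT}, and bounds for unit equations, \cite{AV}, but that route does not identify the exponent. For recent work on products of two translates of a set, see \cite{FHZ}.

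Our main result is the following theorem.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $n,M\geq2$ be integers with $n\leq 2^M$, and let $A,B\subset\C$ be finite sets with at least $n$ elements each. Then there is $b\in B$ such that
\begin{equation}\label{mainest}
|Z\cdot(A+b)^*|\geq |Z|\,n\exp\left(-C\sqrt{\log n\,\log M}\right)
\end{equation}
for every $Z\subset\C^*$ with $|Z|\leq2^M$.
\end{theorem}

Nothing is assumed about the structure of $Z$, and $Z$ may depend on $b$. The growth factor is $n^{1-o(1)}$ as long as $\log|Z|\leq n^{o(1)}$. Some restriction on the size of $Z$ is needed, since a finitely generated abelian group has finite subsets which are almost invariant under its generators. As $B$ is arbitrary, the theorem says that fewer than $n$ complex numbers $b$ violate \eqref{mainest}.

\begin{corollary}\label{cor}
Let $A,B\subset\C$ with $|A|=|B|=n\geq3$, let $k\geq2$, and put $\Lambda=\exp(\sqrt{\log n\,\log\log n})$.

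(i) For some $b\in B$, both $A\cdot(A+b)$ and $(A+b):A$ have at least $n^2\Lambda^{-O(1)}$ elements.

(ii) For some $b\in B$, one has $|(A+b)^{(k)}|\geq n^k\Lambda^{-O_k(1)}$.

(iii) Both $(A+B)\cdot(A+B)$ and $(A+B):(A+B)$ have at least $|A+B|\,n\,\Lambda^{-O(1)}$ elements.

(iv) The $k\times k$ matrices with entries in $A$ have at least $n^k\Lambda^{-O_k(1)}$ distinct determinants.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $M=k\lceil\log_2n\rceil$, taking $k=2$ in (i) and (iii). For (i), let $Z$ be $A^*$ or the set of its inverses. For (iii), do the same with $(A+B)^*$. For (ii), start with $Z=\{1\}$ and replace $Z$ by $Z\cdot(A+b)^*$, $k$ times.

For (iv), consider the matrix whose first row is $(a,y,\dots,y)$, and whose $i$th row, for $i\geq2$, is the first row with the $i$th entry replaced by $x_i$. Its determinant is $a\prod_{i=2}^k(x_i-y)$. Take $B=-A$ and $y=-b$, and iterate as in (ii), starting with $Z=A^*$.
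\end{proof}

Parts (i) and (ii), with $B=\pm A$, give \eqref{new}. Part (i) also gives the exponent $2-o(1)$ for the larger set $A\cdot A\pm A\cdot A$; the proof of the estimate for this set quoted in \cite{RR} had a gap, see \cite{IRR}. Geometrically, (ii) extends the theorem of \cite{RR} on rectangular areas to grids of any dimension: the $N$ points of the Cartesian power $A^k\subset\R^k$ span axis-parallel boxes of $N^{1-o(1)}$ distinct volumes.

Part (iii) implies that $D=A\pm A$ satisfies
$$|D\cdot D|,\ |D:D|\geq|D|^{3/2-o(1)}.$$
For $D=A-A$, Shkredov, \cite{S}, proved the exponents $1+1/12$ and $1+1/8$ respectively, and observed that geometric progressions rule out anything above $3/2$. Part (iii) is also an inverse theorem for \eqref{rr}: if $D\cdot D$ or $D:D$ has at most $|A|^{2+\varepsilon}$ elements, then $|D|\leq|A|^{1+\varepsilon+o(1)}$. Up to the $o(1)$, this confirms a conjecture of Roche-Newton and Zhelezov, \cite{RZ}. Part (iv) is again sharp for $A=\{1,\dots,n\}$; for earlier bounds see \cite{Ar,KPSV}.

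Our losses are subpolynomial rather than logarithmic, so \eqref{rr} itself is not improved when $A+A$ or $A-A$ is very small. We also leave open whether any polynomial in two variables is an expander.

\medskip
The method owes much to the proof of the weak pinned distance theorem by OpenAI, \cite{O}. From that paper we take the passage to a number field, the reading of the product formula as an identity for the cells shared by two distinct points, the resulting variance identity for fibres, and the separation of small cells from large ones. The fibres in \cite{O} are circles, on which one complex coordinate is a M\"obius function of the other. Here the second factor $Z$ is unrelated to $A$, and the main task is to control it. We do so through a growth ratio $e(S)$, similar in spirit to the induced doubling constants of \cite{MRSZ}. Lemma \ref{local} is the ball-growing argument familiar from metric decompositions, see e.g.\ \cite{Ba}, and Lemma \ref{ratios}(iii) follows an argument of Beukers and Zagier, \cite{BZ}.

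The proof runs as follows. Write the shift as $-y$, and call $y$ a pin. The number $x-y$ is small at a place of the field when $x$ and $y$ lie in a common small ball, or cell. We may assume that $Z$ has height at most $O(M)$ times that of $A-y$. A product $z(x-y)$ can then be small at only a limited number of places and scales. Hence different cells around $y$ yield mostly different products, and $e$ is superadditive over cells, up to a factor depending on $M$.

If a fair share of the coincidences between points of $A$ and pins occur in cells with few points, we apply induction to these cells. Otherwise the product formula forces large fibres of the map $(z,x)\mapsto z(x-y)$ to be equidistributed among the cells. But a product always carries some information about the absolute values of its factors, so the fibres cannot be large. This argument needs the heights of the points to be comparable, and the last part of the proof reduces to that case.

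\section{Proof of Theorem \ref{main}}

\subsection{Heights and growth ratios}
Fix an integer $M\geq2$ and a number field $K$. No constant below depends on either of them. For a place $v$ of $K$, let $|\cdot|_v$ be the absolute value extending the usual real or $p$-adic one on $\Q$, and write
$$\int g(v)\,dv=\sum_v\frac{[K_v:\Q_v]}{[K:\Q]}\,g(v).$$
The infinite places have total mass $1$, and the product formula says that $\int\log|a|_v\,dv=0$ for $a\in K^*$. Put
$$h(a)=\int\log^+|a|_v\,dv,\qquad H(a)=h(a)+1,\qquad \|a\|=\int\bigl|\log|a|_v\bigr|\,dv,$$
the last for $a\neq0$ only. We use the standard facts, see \cite{BG}, that $\|a\|=2h(a)=2h(1/a)$, that $\|a/b\|$ is a pseudometric on $K^*$, and that each of $H(a\pm b)$, $H(ab)$, $H(a/b)$ is at most $H(a)+H(b)$.

The \emph{growth ratio} of a finite set $S\subset K^*$ is
$$e(S)=\min\left\{\frac{|Z\cdot S|}{|Z|}:\ Z\subset K^*,\ 1\leq|Z|\leq2^M\right\}.$$
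It is monotone in $S$ and invariant under dilations. One has $e(\emptyset)=0$, and $1\leq e(S)\leq|S|$ otherwise. For disjoint finite sets $A,B\subset K$ put
$$T(A,B)=\sum_{y\in B}e(A-y).$$
The elements of $B$ are called \emph{pins}. If $|A|=|B|=n\geq1$, we call $(A,B)$ a \emph{configuration of size $n$}, and
$$\eta(A,B)=T(A,B)/n^2\in[1/n,1]$$
its \emph{efficiency}. These quantities do not change when one invertible affine map of $K$ is applied to both $A$ and $B$.

Let $V(x)$ be the infimum of the efficiencies of configurations of size at most $x$, with $V(x)=1$ for $x<1$. Thus $V$ is non-increasing.

\begin{proposition}\label{key}
For $2\leq n\leq2^M$ one has $V(n)\geq\exp(-O(\sqrt{\log n\log M}))$.
\end{proposition}

Let us deduce Theorem \ref{main}. Suppose that for each $b\in B$ some set $Z_b$ violates \eqref{mainest}. Choose disjoint sets $A'\subset A$ and $B'\subset-B$ of size $\lfloor n/2\rfloor$. Consider the $\Q$-algebra generated by the finite set $\{0\}\cup A'\cup B'\cup\bigcup_bZ_b$ and the inverses of all its non-zero differences. By the Nullstellensatz, its quotient by a maximal ideal is a number field $K$. The quotient map is injective on the above finite set and does not enlarge product sets. Hence the image of $(A',B')$ has efficiency less than $3\exp(-C\sqrt{\log n\log M})$. For large $C$ this contradicts Proposition \ref{key}.

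It remains to prove the proposition. We record one simple observation for unequal sizes. If $A'\subset A$ and $1\leq|A'|\leq|B|$, let $B'$ consist of the $|A'|$ pins with the smallest values of $e(A'-y)$. Then
\begin{equation}\label{avg}
T(A,B)\geq T(A',B)\geq|A'|\,|B|\,\eta(A',B').
\end{equation}

\subsection{Superadditivity of the growth ratio}
We first show that the test set $Z$ may be assumed to have controlled height.

\begin{lemma}\label{local}
Let $S\subset K^*$ be finite and non-empty, with $\|s\|\leq R$ for all $s\in S$. There is $Z\subset K^*$ with $1\leq|Z|\leq2^M$, such that $|Z\cdot S|\leq2e(S)|Z|$ and $\|z\|\leq2MR$ for all $z\in Z$.
\end{lemma}

\begin{proof}
Let $Z_0$ attain $e(S)$. Pick $z_0\in Z_0$ and consider the balls
$$\{z\in Z_0:\|z/z_0\|\leq2jR\},\qquad 0\leq j\leq M.$$
As $|Z_0|\leq2^M$, for some $j<M$ the $(j+1)$st ball has at most twice as many elements as the $j$th. Call the $j$th ball a cluster, delete the $(j+1)$st ball, and repeat with the remaining set until it is exhausted.

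The clusters contain at least half of $Z_0$. Points of different clusters are more than $2R$ apart, so the products of different clusters with $S$ are disjoint. Hence some cluster $Z$ has $|Z\cdot S|\leq2e(S)|Z|$. Divide it by its centre.
\end{proof}

The next lemma drives the induction. For a place $v$ and $t\in\R$ write
$$S_{v,t}=\{s\in S:\ |s|_v\leq e^t\}.$$

\begin{lemma}\label{balls}
Under the assumptions of Lemma \ref{local},
$$\int\!\!\int_{-\infty}^0e(S_{v,t})\,dt\,dv\ll MR\,e(S).$$
\end{lemma}

\begin{proof}
Take $Z$ from Lemma \ref{local}. Let $m_v$ be a median of $\log|z|_v$ over $z\in Z$, and let $Z_v=\{z\in Z:\log|z|_v\leq m_v\}$. Then $|Z_v|\geq|Z|/2$. Moreover $|m_v|$ is at most twice the mean of $\bigl|\log|z|_v\bigr|$, so $\int|m_v|\,dv\leq4MR$.

If $w\in Z_v\cdot S_{v,t}$, then $t\geq\log|w|_v-m_v$. For a given $w\in Z\cdot S$, the pairs $(v,t)$ with $t<0$ for which this happens have measure at most $\|w\|+4MR\leq7MR$. Therefore
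$$\frac{|Z|}2\int\!\!\int_{-\infty}^0e(S_{v,t})\,dt\,dv\leq\int\!\!\int_{-\infty}^0|Z_v\cdot S_{v,t}|\,dt\,dv\leq7MR\,|Z\cdot S|.$$
It remains to use $|Z\cdot S|\leq2e(S)|Z|$.
\end{proof}

A similar statement holds for layers of different heights. It is important that the number of layers does not enter the bound.

\begin{lemma}\label{layers}
Let $S\subset K^*$ be finite, and let $S_j\subset S$, $j\in\mathbb Z$, be such that $2^j\leq\|s\|\leq2^{j+3}$ for all $s\in S_j$. Then $\sum_je(S_j)\ll M\,e(S)$.
\end{lemma}

\begin{proof}
Let $Z$ attain $e(S)$, and let $\nu(w,r)$ be the number of $z\in Z$ with $\|z/w\|\leq r$. Writing $r=2^j$, put
$$Z_j=\{z\in Z:\ \nu(z,17r)\leq2\nu(z,r/4)\}.$$
For $z\in Z$, the function $\nu(z,\cdot)$ is non-decreasing with values in $[1,2^M]$. The intervals $[r/4,17r]$ have bounded overlap, so each $z$ is missing from only $O(M)$ of the sets $Z_j$.

Suppose that $w=zs$ with $z\in Z_j$ and $s\in S_j$, so that $r\leq\|z/w\|\leq8r$. By the triangle inequality,
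$$1\leq\nu(w,9r)\leq\nu(z,17r)\leq2\nu(z,r/4)\leq2\bigl(\nu(w,9r)-\nu(w,r/2)\bigr).$$
Thus $\nu(w,9r)\geq\max\{1,2\nu(w,r/2)\}$. For a given $w$, this can happen for only $O(M)$ values of $j$. Using also $e(S_j)\leq e(S)$, we get
\begin{align*}
|Z|\sum_je(S_j)&\leq\sum_j|Z_j\cdot S_j|+e(S)\sum_j|Z\setminus Z_j|\\
&\ll M|Z\cdot S|+M|Z|e(S)=2M|Z|e(S).\qedhere
\end{align*}
\end{proof}

\subsection{A variance estimate}
The following lemma quantifies the fact that a sum of two independent random variables carries information about each of them.

\begin{lemma}\label{variance}
Let $U,N$ be independent real random variables, and $W$ a random variable which determines $U+N$, all three taking finitely many values. Let $F$ be the distribution function of an integrable random variable $\xi$. Put
$$\delta=\E|U-U'|,\qquad L=\E|U|+\E|N|+\E|\xi|,$$
where $U'$ is an independent copy of $U$. If $\delta>0$, then
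$$\int_\R\Var\bigl(\E[F(t-U)\mid W]\bigr)\,dt\gg\frac{\delta^4}{L^3}.$$
\end{lemma}

\begin{proof}
Write $\varphi_U,\varphi_N,\varphi_\xi$ for the characteristic functions. For each value of $W$, the function $t\mapsto\E[F(t-U)\mid W]-\E F(t-U)$ is a difference of distribution functions of two integrable laws. By Plancherel's theorem, the integral in the lemma equals
\begin{equation}\label{planch}
\frac1{2\pi}\int_\R|\varphi_\xi(\theta)|^2\,\Var\bigl(\E[e^{i\theta U}\mid W]\bigr)\frac{d\theta}{\theta^2}.
\end{equation}
Put $f=1-|\varphi_U|^2$ and $g=1-|\varphi_N|^2$. The variable $e^{i\theta(U+N)}$ is a function of $W$. Its variance is $1-|\varphi_U\varphi_N|^2\leq f+g$, and its covariance with $e^{i\theta U}$ has modulus $|\varphi_N|f$. By the Cauchy--Schwarz inequality,
$$\Var\bigl(\E[e^{i\theta U}\mid W]\bigr)\geq\frac{|\varphi_N|^2f^2}{f+g},$$
where $0/0$ is read as $0$. On $I=[-\frac1{2L},\frac1{2L}]$ both $|\varphi_N|$ and $|\varphi_\xi|$ are at least $1/2$. Applying Cauchy--Schwarz again, we see that \eqref{planch} is
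$$\gg\left(\int_If\,\frac{d\theta}{\theta^2}\right)^2\Big/\int_\R(f+g)\frac{d\theta}{\theta^2}.$$
Now $f(\theta)=\E(1-\cos\theta(U-U'))$, and similarly for $g$. For real $u$,
$$\int_\R\frac{1-\cos\theta u}{\theta^2}\,d\theta=\pi|u|,\qquad\int_I\frac{1-\cos\theta u}{\theta^2}\,d\theta\gg\frac{u^2}{|u|+L}.$$
The first formula bounds the denominator by $2\pi L$. The second, with the convexity of $u\mapsto u^2/(u+L)$ on $[0,\infty)$ and the bound $\delta\leq2L$, gives $\int_If\,d\theta/\theta^2\gg\delta^2/L$.
\end{proof}

\subsection{Cells and the product formula}
For each place $v$ and each $t\in\R$ we define a family of subsets of $K$, the \emph{cells of level $(v,t)$}, with a measure $\mu_{v,t}$ on it.

If $v$ is finite, the cells are the closed balls of radius $e^t$. They partition $K$, and $\mu_{v,t}$ is the counting measure. If $v$ is infinite, embed $K$ in $\C$ by means of $v$. The cells are then the intersections of $K$ with the closed discs of diameter $e^t$, indexed by their centres, and $\mu_{v,t}$ is the Lebesgue measure on the centres divided by the area of one disc.

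In both cases two points of a cell are at distance at most $e^t$, and the cells containing a given point have total measure $1$. For $a\neq b$,
$$\mu_{v,t}\{Q:\ a,b\in Q\}=F_v(t-\log|a-b|_v).$$
Here $F_v$ is the indicator function of $[0,\infty)$ if $v$ is finite. If $v$ is infinite, $F_v(u)$ is the relative area of the overlap of two discs of diameter $1$ whose centres are $e^{-u}$ apart. So $F_v$ is the distribution function of a random variable $\xi_v\geq0$. One has $\xi_v=0$ at the finite places, and $\E\xi_v=O(1)$ at the infinite ones, since $1-F_v(u)\ll e^{-u}$.

We write $dQ$ for $d\mu_{v,t}(Q)\,dt\,dv$. For $a\neq b$, the product formula gives
\begin{equation}\label{pf}
\int\!\!\int_\R\bigl(F_v(t-\log|a-b|_v)-F_v(t)\bigr)\,dt\,dv=-\int\log|a-b|_v\,dv=0,
\end{equation}
and the integral converges absolutely. Furthermore, the cells with $t<0$ which contain both $a$ and $b$ have measure
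\begin{equation}\label{low}
\int\!\!\int_{-\infty}^0F_v(t-\log|a-b|_v)\,dt\,dv\leq\int\log^+\frac1{|a-b|_v}\,dv=h(a-b).
\end{equation}

Let $(A,B)$ be a configuration of size $n$ with $H(a)\leq R$ for all $a\in A\cup B$, and let $1\leq m\leq n$ be an integer. Call a cell \emph{fine} if its level has $t<0$ and it contains at most $m$ points of $A\cup B$. All other cells are \emph{coarse}. For $a,b\in A\cup B$ define
$$\kappa(a,b)=\int\!\!\int_\R\bigl(\mu_{v,t}\{Q\text{ coarse}:\ a,b\in Q\}-F_v(t)\bigr)\,dt\,dv.$$

\begin{lemma}\label{kernel}
These integrals converge absolutely, and the following hold.

(i) If $a\neq b$, then $-\kappa(a,b)$ is the measure of the fine cells containing $a$ and $b$. In particular, $\kappa(a,b)\leq0$.

(ii) $0\leq\kappa(a,a)\ll nR/m$.

(iii) If $\sigma:A\cup B\to\R$ has sum zero, and $\sigma(Q)$ denotes the sum of $\sigma$ over $Q\cap(A\cup B)$, then
$$\sum_{a,b}\sigma(a)\sigma(b)\kappa(a,b)=\int_{\coarse}\sigma(Q)^2\,dQ.$$
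\end{lemma}

\begin{proof}
Part (i) follows from \eqref{pf}, the measure in question being finite by \eqref{low}.

In (ii), the integrand is $1-F_v(t)\geq0$ for $t\geq0$, and this range contributes $\int\E\xi_v\,dv=O(1)$. For $t<0$ we have $F_v(t)=0$, and a coarse cell containing $a$ contains at least $m$ other points of $A\cup B$. By \eqref{low}, this range contributes at most $\frac1m\sum_{b\neq a}h(a-b)\leq4nR/m$.

Part (iii) follows by expanding the square, since the terms $F_v(t)$ cancel.
\end{proof}

\subsection{Regular configurations}
For a configuration $(A,B)$ put
$$d_y(x,x')=\left\|\frac{x-y}{x'-y}\right\|,\qquad\Delta(A,B)=\frac1{n^3}\sum_{x,x'\in A}\sum_{y\in B}d_y(x,x').$$
These quantities are affine invariants. Call the configuration \emph{regular} if, after an affine change of coordinates, there is $R$ such that
$$H(a)\leq R\ \text{ for all }a\in A\cup B,\qquad\Delta(A,B)\geq c_0R.$$
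Here $c_0>0$ is an absolute constant, which will be fixed in the proof of Proposition \ref{reduction}. The next argument works for any fixed value of $c_0$.

\begin{proposition}\label{regular}
Let $(A,B)$ be a regular configuration of size $n$, and $1\leq m\leq n$ an integer. Then
$$\eta(A,B)\gg M^{-4}\min\left\{\frac mn,\,V(m)\right\}.$$
\end{proposition}

\begin{proof}
Write $\eta=\eta(A,B)$, and for a cell $Q$ put $\alpha=|A\cap Q|$ and $\beta=|B\cap Q|$. Note that $\|x-y\|\leq4R$ for $x\in A$ and $y\in B$.

\medskip
{\sf Step 1. The fibres are not equidistributed.}
Fix a pin $y$, and let $Z$ be given by Lemma \ref{local} for $S=A-y$. Choose $X\in A$ and $z\in Z$ independently and uniformly, and put $W=z(X-y)$. Define the random function
$$\sigma_y(x)=\PP(X=x\mid W)-\PP(X=x),$$
which has sum zero and vanishes on $B$.

Fix a place $v$, and put $U=\log|X-y|_v$ and $N=\log|z|_v$. These are independent, and $U+N=\log|W|_v$. The cells of level $(v,t)$ containing $y$ form a probability space, so by Jensen's inequality
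\begin{align*}
\int_{Q\ni y}\sigma_y(Q)^2\,d\mu_{v,t}(Q)&\geq\Bigl(\sum_{x\in A}\sigma_y(x)F_v(t-\log|x-y|_v)\Bigr)^2\\
&=\bigl(\E[F_v(t-U)\mid W]-\E F_v(t-U)\bigr)^2.
\end{align*}
Take expectations, integrate in $t$, and apply Lemma \ref{variance}, denoting its parameters by $\delta_{y,v}$ and $L_{y,v}$. The average over $y$ of $\int\delta_{y,v}\,dv$ is $\Delta(A,B)\gg R$, while $\int L_{y,v}\,dv\ll MR$ for every $y$. By H\"older's inequality in the variables $(y,v)$,
\begin{equation}\label{lower}
\frac1n\sum_{y\in B}\E\int_{Q\ni y}\sigma_y(Q)^2\,dQ\gg\frac{R^4}{(MR)^3}=\frac R{M^3}.
\end{equation}

\medskip
{\sf Step 2. An upper bound for the same quantity.}
Let $X'$ be a copy of $X$ which is conditionally independent of $X$ given $W$, and let $X''$ be an independent copy. By Lemma \ref{kernel}(iii),
$$\E\int_{\coarse}\sigma_y(Q)^2\,dQ=\E\kappa(X,X')-\E\kappa(X,X'').$$
Given $W$, the variable $X$ is uniform on the corresponding fibre, so
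$$\PP(X=X')=\frac{|Z\cdot(A-y)|}{|Z|\,n}\leq\frac{2e(A-y)}n.$$
Parts (i) and (ii) of Lemma \ref{kernel} therefore give
$$\E\kappa(X,X')\ll\frac{e(A-y)R}m,\qquad-\E\kappa(X,X'')\leq\frac1{n^2}\int_{\fine}\alpha(\alpha-1)\,dQ,$$
the first being an upper bound only. For the fine cells containing $y$ we use the trivial bound $\E\sigma_y(Q)^2\leq\PP(X\in Q)=\alpha/n$. Averaging over $y$ and comparing with \eqref{lower}, we obtain
\begin{equation}\label{dich}
\frac R{M^3}\ll\frac{\eta nR}m+\frac1{n^2}\int_{\fine}\bigl(\alpha(\alpha-1)+\alpha\beta\bigr)\,dQ.
\end{equation}

\medskip
{\sf Step 3. Fine cells contain enough pins.}
Put $q=\alpha(\alpha-1)+\beta(\beta-1)-2\alpha\beta$. Lemma \ref{kernel}, applied to $\sigma=1_A-1_B$, gives
$$\int_{\fine}q\,dQ\leq\sum_{a\in A\cup B}\kappa(a,a)\ll\frac{n^2R}m.$$
For all non-negative integers $\alpha,\beta$,
$$\alpha(\alpha-1)+\alpha\beta\leq2q+9\beta\min\{\alpha,\beta\}.$$
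Indeed, $2q-\alpha(\alpha-1)-\alpha\beta=\alpha(\alpha-1)+2\beta(\beta-1)-5\alpha\beta$. This is non-negative if $\beta=0$, at least $-5\alpha\beta$ if $\alpha\leq\beta$, and at least $\alpha^2-6\alpha\beta\geq-9\beta^2$ if $\alpha\geq\beta\geq1$. As $\eta n\geq1$, the estimate \eqref{dich} now yields
\begin{equation}\label{dich2}
\frac R{M^3}\ll\frac{\eta nR}m+\frac1{n^2}\int_{\fine}\beta\min\{\alpha,\beta\}\,dQ.
\end{equation}

\medskip
{\sf Step 4. Passing to the fine cells.}
Let $Q$ be a fine cell of level $(v,t)$, so that $\min\{\alpha,\beta\}\leq m$. If $y\in Q$, then $(A\cap Q)-y\subset(A-y)_{v,t}$. Hence, by \eqref{avg},
$$V(m)\,\beta\min\{\alpha,\beta\}\leq T(A\cap Q,B\cap Q)\leq\sum_{y\in B\cap Q}e\bigl((A-y)_{v,t}\bigr).$$
Integrate over the fine cells. At each level the cells containing $y$ have measure $1$, so Lemma \ref{balls} gives
$$V(m)\int_{\fine}\beta\min\{\alpha,\beta\}\,dQ\ll MR\sum_{y\in B}e(A-y)=MR\,\eta n^2.$$
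Substituting this in \eqref{dich2}, we get $M^{-3}\ll\eta n/m+M\eta/V(m)$, as required.
\end{proof}

\subsection{Reduction to regular configurations}
We need some lower bounds for $d_y$ and $\Delta$.

\begin{lemma}\label{ratios}
Let $x,x',y,y'\in K$ be distinct.

(i) $H\left(\dfrac{y-x'}{x-x'}\right)\leq d_y(x,x')+2$. Consequently,
$$H(y)\leq d_y(x,x')+2+H(x)+2H(x').$$

(ii) $H(x)\ll d_y(x,x')+d_{y'}(x,x')+H(y)+H(y')$.

(iii) Every configuration of size at least $3$ has $\Delta\gg1$.
\end{lemma}

\begin{proof}
Put $\lambda=\frac{x-y}{x'-y}$ and $\lambda'=\frac{x-y'}{x'-y'}$. The numbers $\lambda,\lambda',1$ are distinct. Parts (i) and (ii) follow from the identities
$$\frac{y-x'}{x-x'}=\frac1{1-\lambda},\qquad x=y+(y'-y)\frac{\lambda(\lambda'-1)}{\lambda'-\lambda}.$$

For (iii), take distinct $x_0,x_1,x_2\in A$ and distinct $y,y'\in B$. Put $p_i=\frac{x_i-y}{x_0-y}$ and $q_i=\frac{x_i-y'}{x_0-y'}$ for $i=1,2$. Then
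\begin{equation}\label{col}
(p_1-1)(q_2-1)=(p_2-1)(q_1-1)\neq0.
\end{equation}
Consider the number
$$\tau=(p_1^{-1}-1)(q_2^{-1}-1)-(p_2^{-1}-1)(q_1^{-1}-1).$$
By \eqref{col} it is a non-zero multiple of $(p_1q_2)^{-1}-(p_2q_1)^{-1}$. Since $p_1/q_1\neq p_2/q_2$, we have $\tau\neq0$.

Let $\varepsilon_v$ be the sum of $\bigl|\log|p|_v\bigr|$ over $p=p_1,p_2,q_1,q_2$, and let $\varepsilon=\int\varepsilon_v\,dv$. At a finite place, $|\tau|_v\leq e^{\varepsilon_v}$. At an infinite place, replacing the four inverses in $\tau$ by complex conjugates gives $0$, by \eqref{col}. Since $|p^{-1}-\bar p|\leq2\varepsilon_ve^{\varepsilon_v}$, and all the factors involved have modulus at most $2e^{\varepsilon_v}$, we get $|\tau|_v\leq16\varepsilon_ve^{2\varepsilon_v}$. The product formula and Jensen's inequality give $0\leq2\varepsilon+\log(16\varepsilon)$, so $\varepsilon\geq1/20$. Finally,
$$\varepsilon=\sum_{i=1,2}\bigl(d_y(x_i,x_0)+d_{y'}(x_i,x_0)\bigr),$$
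and (iii) follows by averaging.
\end{proof}

\begin{remark}
Part (iii) relies on the infinite places, and it is here that characteristic zero is essential. A finite subfield would violate Theorem \ref{main}.
\end{remark}

\begin{proposition}\label{reduction}
If $c_0$ is small enough, the following holds. Let $n\leq2^M$, and let $\eta_0\in(0,1]$ be a lower bound for the efficiency of all regular configurations of size at most $n$. Then every configuration $(A,B)$ of size $n$ has $\eta(A,B)\gg M^{-2}\eta_0$.
\end{proposition}

\begin{proof}
We may assume that $n\geq4$. Below we construct configurations of size at most $n$ with all heights $H$ at most some $R$, and with $\Delta\gg R$. The implied constants are absolute and do not involve $c_0$. We take $c_0$ smaller than all of them, so that these configurations are regular and have efficiency at least $\eta_0$. Configurations of size $1$ have efficiency $1\geq\eta_0$ as well.

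Let $D\geq1$ be the least number such that, in some affine coordinate, at least $n/2$ pins have $H(y)\leq D$. The minimum exists because $H$ takes finitely many values on $K$ below any given bound. We work in such a coordinate. By minimality, for every invertible affine map $\phi$ of $K$,
\begin{equation}\label{minimal}
|\{y\in B:\ H(\phi(y))<D\}|<n/2.
\end{equation}
Let $C_1\geq4$ be a large absolute constant, and $C_2=20C_1$.

\medskip
{\sf Case 1.} At least $n/4$ points $x\in A$ have $H(x)>C_1D$.

Take $\lceil n/4\rceil$ of these points and split them into the layers $A_j$ defined by $2^j<H(x)\leq2^{j+1}$. Let $B_0$ be the set of pins with $H(y)\leq D$. For $x\in A_j$ and $y\in B_0$ we have $|H(x-y)-H(x)|\leq D$, whence $2^j\leq\|x-y\|\leq2^{j+3}$. Lemma \ref{layers} gives
$$\sum_jT(A_j,B_0)\ll M\,T(A,B).$$
If $C_1$ is large enough, Lemma \ref{ratios}(ii) shows that $d_y(x,x')+d_{y'}(x,x')\gg2^j$ for distinct $x,x'\in A_j$ and distinct $y,y'\in B_0$. So every configuration $(A_j,B')$ of size at least $2$ with $B'\subset B_0$ is regular, with $R=2^{j+1}$. Since $|A_j|\leq|B_0|$, the bound \eqref{avg} gives $T(A_j,B_0)\geq|A_j||B_0|\eta_0$. Summing over $j$, we get $\eta(A,B)\gg\eta_0/M$.

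\medskip
If Case 1 does not occur, there is a set $A_0$ of $\lceil3n/4\rceil$ points $x\in A$ with $H(x)\leq C_1D$, and one of the following three cases occurs.

\medskip
{\sf Case 2.} At least $3n/4$ pins have $H(y)\leq C_2D$.

Let $B_0$ consist of $\lceil3n/4\rceil$ of them. For distinct $x,x'\in A_0$, apply \eqref{minimal} to $\phi(u)=\frac{u-x'}{x-x'}$. By Lemma \ref{ratios}(i), at least $n/4$ pins $y\in B_0$ satisfy $d_y(x,x')\geq D-2$. Together with Lemma \ref{ratios}(iii), this gives $\Delta(A_0,B_0)\gg D$. So $(A_0,B_0)$ is regular, with $R=C_2D$, and $\eta(A,B)\gg\eta_0$.

\medskip
{\sf Case 3.} At least $n/8$ pins have $C_2D<H(y)\leq C_2nD$.

As $n\leq2^M$, there are $R\geq2C_2D$ and a set $B'$ of $\lceil n/(8M)\rceil$ pins with $R/2<H(y)\leq R$. Choose $A'\subset A_0$ of the same size. By Lemma \ref{ratios}(i), for $y\in B'$ and distinct $x,x'\in A'$,
$$d_y(x,x')\geq H(y)-2-3C_1D\geq R/4.$$
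So $(A',B')$ is regular or has size $1$. Hence $T(A,B)\geq|B'|^2\eta_0$, and $\eta(A,B)\gg\eta_0/M^2$.

\medskip
{\sf Case 4.} At least $n/8$ pins have $H(y)>C_2nD$.

We show directly that $e(A_0-y)\gg n/M$ for each such pin, which gives $\eta(A,B)\gg1/M$. Put $S=A_0-y$, so that $\|s\|\leq4H(y)$ on $S$. Let $\gamma_v=\log2$ at the infinite places, and $\gamma_v=0$ at the finite ones. For $x\in A_0$ define
$$t_v(x)=-\gamma_v-\sum_{x'\in A_0\setminus\{x\}}\log^+\frac1{|x-x'|_v}\leq0,$$
and let $I_v(x)$ be the possibly empty interval $[\,\log|x-y|_v,\ t_v(x))$.

If $t\in I_v(x)$, then $S_{v,t}=\{x-y\}$. Indeed, another point $x'\in A_0$ with $|x'-y|_v\leq e^t$ would satisfy $|x-x'|_v\leq e^{t+\gamma_v}<|x-x'|_v$. Thus for each $v$ the intervals $I_v(x)$ are disjoint subsets of $(-\infty,0)$, on which $e(S_{v,t})=1$. The length of $I_v(x)$ is at least $\log^+(1/|x-y|_v)+t_v(x)$, so
$$\int|I_v(x)|\,dv\geq h(x-y)-1-\sum_{x'\in A_0\setminus\{x\}}h(x-x')\geq H(y)-2nC_1D\geq\frac{H(y)}2.$$
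Summing over $x$ and applying Lemma \ref{balls}, we get $|A_0|H(y)\ll MH(y)e(S)$, as claimed.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Let $0<\rho<1$ and $1\leq x\leq2^M$. Consider a regular configuration of size $n\leq x$. If $\rho n<1$, its efficiency is at least $1/n>\rho$. Otherwise Proposition \ref{regular}, with $m=\lfloor\rho n\rfloor$, shows that its efficiency is $\gg M^{-4}\min\{\rho,V(\rho x)\}$. By Proposition \ref{reduction}, there is an absolute constant $c\in(0,1)$ such that
$$V(x)\geq cM^{-6}\min\{\rho,\,V(\rho x)\}.$$

Now let $2\leq n\leq2^M$, and iterate this inequality $J=\lfloor\log n/\log(1/\rho)\rfloor+1$ times, starting from $x=n$. As $V(\rho^Jn)=1$, we obtain
$$V(n)\geq(cM^{-6})^J\rho.$$
With the choice $\log(1/\rho)=\sqrt{\log n\log M}$, this gives
$$\log\frac1{V(n)}\ll\sqrt{\log n\log M}+\log M.$$
If $M\leq n$, the second term is at most the first. If $M>n$, the trivial bound $V(n)\geq1/n$ is already sufficient. This proves Proposition \ref{key}, and with it Theorem \ref{main}. \qed

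\end{document}
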